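\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}

\title{A short proof of a power saving for 2-increasing sequences of triples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sequence of triples in $\{1,\dots,n\}^3$ is \emph{2-increasing} if every
term exceeds every earlier term in at least two coordinates. Gowers and Long
proved that such a sequence has length at most $n^{2-\epsilon}$ for a tiny
constant $\epsilon>0$, by an induction whose base case comes from the triangle
removal lemma. We give a short, self-contained proof that uses neither
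induction nor the removal lemma, and that gives the bound $n^{1.997}$. The
order of the terms plays no part in it, so the same bound holds for
2-comparable sets of triples.
\end{abstract}

\section{Introduction}

Po-Shen Loh~\cite{Loh} has asked a question about triples of integers for which
the pigeonhole principle gives an upper bound in one line, and for which every
substantial improvement has needed heavy tools. The purpose of this paper is to
show that one can save a power of $n$ with little more than H\"older's
inequality.

\subsection{2-increasing sequences of triples}

We write $[n]=\{1,\dots,n\}$.

\begin{definition}
For triples $x$ and $y$, write $x<_2y$ if $x_i<y_i$ for two or more indices
$i$. A sequence $x^1,\dots,x^N$ is \emph{2-increasing} if $x^k<_2x^l$ for all
$k<l$.
\end{definition}

Loh's problem is to estimate $F(n)$, the greatest length of a 2-increasing
sequence in $[n]^3$. A term is determined by its first two coordinates, so
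$F(n)\le n^2$. In the other direction, list the triples $(a,b,c)\in[m]^3$
lexicographically and replace each by $((a,b),(a,c),(b,c))$, with pairs also
ordered lexicographically. This shows that $F(m^2)\ge m^3$, and the exponent
$3/2$ is conjectured to be the right one~\cite{GL}.

Loh deduced from the triangle removal lemma~\cite{RS,Fox} that
$F(n)\le n^2/\exp(\Omega(\log^*n))$. Gowers and Long then obtained a power
saving.

\begin{theorem}[Gowers and Long~\cite{GL}]\label{thm:GL}
There is a constant $\epsilon>0$ such that $F(n)\le n^{2-\epsilon}$ for all $n$.
\end{theorem}

Their proof cuts the cube into $k^3$ cells and uses the absence of
$<_2$-cycles to show that only $O(k^2)$ cells are occupied. Most of these are
grouped into families on which an inductive hypothesis can be applied
efficiently, and the rest are controlled by Loh's bound. That last step forces
$k$, and hence $1/\epsilon$, to be a tower of height about $12000$. We know of
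no other proof of the theorem.

\subsection{2-comparable sets}

The problem has an older relative in which the order of the terms is forgotten.

\begin{definition}
A set $T$ of triples is \emph{2-comparable} if any two distinct $x,y\in T$
satisfy $x<_2y$ or $y<_2x$.
\end{definition}

Let $G(n)$ be the greatest size of a 2-comparable subset of $[n]^3$, so that
$F(n)\le G(n)\le n^2$. This function also appears in the study of tripod
packings and monotone matrices: see \cite{HS}, and \cite[Section 4.3]{ADMOS} for
a survey. Tiskin~\cite{Tiskin} proved that $G(n)=o(n^2)$, and the best upper
bound we have seen is the $\log^*$ bound above. Gowers and Long showed that
$G(n)\ge n^{1.546}$ for arbitrarily large $n$, and asked for a power saving,
which their method does not give because 2-comparable sets may contain cycles.
For the analogous problem with $d$-tuples compared in $d-1$ coordinates, Fox,
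Sudakov and Wigderson~\cite{FSW} obtain a power saving when $d\ge4$.

\subsection{The main result}

We shall prove the following strengthening of Theorem~\ref{thm:GL}.

\begin{theorem}\label{thm:main}
For all $n$ we have $F(n)\le G(n)\le n^{1.997}$.
\end{theorem}

Here is the idea. Pick a random triple from a 2-comparable set, and then pick
again, keeping one coordinate fixed. We ask how far another coordinate moves,
once the coordinates have been rescaled to be roughly uniform on $[0,1]$. For
independent picks the average distance would be about $1/3$. We show that,
whatever the distribution, 2-comparability makes one of the six average
distances at most $1/4$. On the other hand, a set of size close to $n^2$ carries
a distribution, found by maximizing a trilinear form, for which all six are
greater than $1/4$.

Several of the ingredients are borrowed. The maximum we consider is a version of
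the $p$-spectral radius of a hypergraph~\cite{KLM}. Its closest antecedent in
this problem is the continuous relaxation in \cite[Section 3.2]{GL}, which
Gowers and Long used for their lower bound, and for which they proved a
first-order optimality condition similar to the one in Lemma~\ref{lem:max}. The
product trick at the end of the proof is also in their paper.
Lemma~\ref{lem:rank}(iii) is a classical inequality of Plackett~\cite{Plackett},
and Lemma~\ref{lem:event} consists of two standard consequences of
hypercontractivity, a correlation bound and small-set expansion (see
\cite{AG,OD}). All of these are proved below.

\section{An upper bound for 2-comparable sets}

As in \cite{GL}, we allow the three sides of the box to differ.
Theorem~\ref{thm:main} is the case $r=s=t=n$ of the next statement, since
$1200/601<1.997$.

\begin{theorem}\label{thm:box}
There is a constant $\theta<2/3$ such that $|T|\le(rst)^\theta$ for every
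2-comparable set $T\subset[r]\times[s]\times[t]$. One may take $\theta=400/601$.
\end{theorem}

Throughout this section $T$ is a non-empty 2-comparable subset of
$[r]\times[s]\times[t]$. We shall use the definition in the following form.
\begin{equation}\tag{$*$}\label{star}
\parbox{0.8\textwidth}{If two distinct triples of $T$ agree in one coordinate,
then one of them is strictly smaller than the other in both remaining
coordinates.}
\end{equation}

\subsection{Some coordinate does not move far}

Let $L$ be a real random variable with finitely many values. Its \emph{rank} is
the random variable $U=u(L)$, where $u$ is the non-decreasing function
$u(a)=\P(L<a)+\frac12\P(L=a)$.

\begin{lemma}\label{lem:rank}
Let $U$ be the rank of $L$.
\begin{enumerate}[(i)]
\item We have $\E U=1/2$ and $\Var U\le1/12$.
\item If $L$ takes each value with probability at most $\eta$, then
$|\P(U\le y)-y|\le\eta/2$ for all $y\in[0,1]$.
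\item If $L'$ is an independent copy of $L$, then
$\E|L-L'|\le(\frac43\Var L)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Realize $L$ as a non-decreasing step function of a uniform point
$\omega\in[0,1]$. Then $U$ is the midpoint of the step containing $\omega$. Thus
$U=\E(\omega\mid L)$, which gives (i). Under the hypothesis of (ii) we have
$|U-\omega|\le\eta/2$, which gives (ii). Finally,
$\E(\sgn(L-L')\mid L)=2U-1$, so by symmetry
\[
\E|L-L'|=2\,\E\big(L\sgn(L-L')\big)=4\Cov(L,U).
\]
Now (iii) follows from (i) and the Cauchy--Schwarz inequality.
\end{proof}

Let $X=(X_1,X_2,X_3)$ be a random element of $T$, with any distribution, and let
$U_j=u_j(X_j)$ be the rank of $X_j$. Given $i$, let $X'$ be a second sample from
the conditional distribution of $X$ given $X_i$. That is, $X'_i=X_i$, and given
this common value $X$ and $X'$ are independent and identically distributed. For
$j\ne i$ put
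\[
D_{ij}=\E\,|u_j(X_j)-u_j(X'_j)|.
\]

\begin{lemma}\label{lem:near}
There exist $i\ne j$ such that $D_{ij}\le1/4$.
\end{lemma}

\begin{proof}
For $\{i,j,k\}=\{1,2,3\}$ let $L_i=U_j+U_k-\frac12U_i$. When we pass from $X$ to
a triple $X'$ with the same $i$th coordinate, $U_i$ is unchanged, and by
\eqref{star} the ranks $U_j$ and $U_k$ move in the same direction. Therefore
$D_{ij}+D_{ik}=\E|L_i-L_i'|$, where $L_i'$ is the value of $L_i$ at $X'$.
Applying Lemma~\ref{lem:rank}(iii) conditionally on $X_i$, we get
\[
D_{ij}+D_{ik}\le\E\big(\tfrac43\Var(L_i\mid X_i)\big)^{1/2}
\le\big(\tfrac43\Var L_i\big)^{1/2}.
\]
The coefficient $\frac12$ was chosen because of the identity
\[
(b+c-\tfrac a2)^2+(c+a-\tfrac b2)^2+(a+b-\tfrac c2)^2=\tfrac94(a^2+b^2+c^2),
\]
which gives $\sum_i\Var L_i=\frac94\sum_i\Var U_i\le\frac9{16}$. By
Cauchy--Schwarz, the six numbers $D_{ij}$ add up to at most
$(3\cdot\frac43\cdot\frac9{16})^{1/2}=\frac32$.
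\end{proof}

\subsection{Choosing the random triple}

Fix $1<p<2$. Let $M$ be the maximum of
\[
\sum_{x\in T}f_1(x_1)f_2(x_2)f_3(x_3)
\]
over all non-negative functions $f_1,f_2,f_3$ on $[r],[s],[t]$ such that
$\sum_af_i(a)^p=1$ for each $i$. Constant functions show that
\begin{equation}\label{eq:size}
|T|\le M(rst)^{1/p},
\end{equation}
so our aim is to bound $M$ for some $p>3/2$. For a random variable $W$ we write
$\|W\|_p=(\E|W|^p)^{1/p}$.

\begin{lemma}\label{lem:max}
There is a random element $X$ of $T$ such that $\P(X_i=a)\le1/M$ for all $i$ and
$a$, and such that
\begin{equation}\label{eq:hyp}
\E\,\phi(X_i)\psi(X_j)\le\|\phi(X_i)\|_p\,\|\psi(X_j)\|_p
\end{equation}
for all $i\ne j$ and all non-negative functions $\phi$ and $\psi$.
\end{lemma}

\begin{proof}
Take $f_1,f_2,f_3$ that attain the maximum, and for $x\in T$ set
\[
\P(X=x)=f_1(x_1)f_2(x_2)f_3(x_3)/M.
\]
By symmetry it is enough to treat $i=1$ and $j=2$. Let $w(a)$ be the sum of
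$f_2(x_2)f_3(x_3)$ over those $x\in T$ with $x_1=a$, so that
$\P(X_1=a)=f_1(a)w(a)/M$. By \eqref{star}, no value of $x_2$ or of $x_3$ is
repeated in this sum. Since $f_i\le1$ and $p<2$, it follows that
$w(a)\le\frac12\sum f_2^2+\frac12\sum f_3^2\le1$. This proves the first
assertion.

The function $f_1$ maximizes $\sum_af_1(a)w(a)$, and the maximum is $M$, so the
equality case of H\"older's inequality gives $w=Mf_1^{p-1}$. Thus
$\P(X_1=a)=f_1(a)^p$, and in the same way $\P(X_2=a)=f_2(a)^p$. Hence
$\phi f_1$ and $\psi f_2$ have $\ell_p$ norms $\|\phi(X_1)\|_p$ and
$\|\psi(X_2)\|_p$, and the definition of $M$ gives
\[
M\,\E\,\phi(X_1)\psi(X_2)=\sum_{x\in T}(\phi f_1)(x_1)(\psi f_2)(x_2)f_3(x_3)
\le M\,\|\phi(X_1)\|_p\,\|\psi(X_2)\|_p.\qedhere
\]
\end{proof}

Inequality \eqref{eq:hyp} limits how much one coordinate can tell us about
another. To make this precise, define for $v\in[0,1]$
\[
m_p(v)=\max\big\{\,p(2-p)v(1-v),\ \ v-v^{3-p},\ \ (1-v)-(1-v)^{3-p}\,\big\}.
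\]
Each of the three expressions has derivative between $-1$ and $1$, so $m_p$ is
1-Lipschitz.

\begin{lemma}\label{lem:event}
Let $X$ satisfy \eqref{eq:hyp} and let $i\ne j$. Let $B$ be the indicator of an
event of probability $v$ that depends only on $X_j$, and let
$b=\E(B\mid X_i)$. Then $\E\,b(1-b)\ge m_p(v)$.
\end{lemma}

\begin{proof}
Note that $\E b=v$ and $\E\,bB=\E b^2$. If $\E W=0$ and $W$ is bounded, then
$\|1+\tau W\|_p=1+\frac{p-1}2\tau^2\E W^2+O(\tau^3)$ as $\tau\to0$. Apply
\eqref{eq:hyp} to $1+\tau(b-v)$ and $1+\tau(p-1)(B-v)$, and compare the
coefficients of $\tau^2$. We find that
\[
(p-1)\Var b\le\tfrac{p-1}2\big(\Var b+(p-1)^2v(1-v)\big),
\]
or $\Var b\le(p-1)^2v(1-v)$. As $\E\,b(1-b)=v(1-v)-\Var b$, this is the first of
the three bounds.

For the second, apply \eqref{eq:hyp} to $b$ and $B$, and then H\"older's
inequality to $b^p=b^{2-p}(b^2)^{p-1}$. This gives
\[
(\E b^2)^p\le v\,\E b^p\le v^{3-p}(\E b^2)^{p-1},
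\]
so $\E b^2\le v^{3-p}$, as required. The third bound is the second one for
$1-B$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:box}}

Take $X$ from Lemma~\ref{lem:max} and $i,j$ from Lemma~\ref{lem:near}. For
$y\in[0,1]$ let $b_y=\P(U_j\le y\mid X_i)$. The probability that exactly one of
$u_j(X_j)$ and $u_j(X'_j)$ is at most $y$ is $2\,\E\,b_y(1-b_y)$, and its
integral over $y$ is $D_{ij}$. By Lemma~\ref{lem:event},
Lemma~\ref{lem:rank}(ii) with $\eta=1/M$, and the Lipschitz property of $m_p$,
\begin{equation}\label{eq:key}
\frac14\ge D_{ij}\ge2\int_0^1m_p\big(\P(U_j\le y)\big)\,dy
\ge2\int_0^1m_p(v)\,dv-\frac1M.
\end{equation}

Consider first $p=3/2$. The first expression in the definition of $m_p$ is then
$\frac34v(1-v)$, which has integral exactly $1/8$. The second is strictly larger
when $0<v<1/9$, since
\begin{equation}\label{eq:gain}
v-v^{3/2}-\tfrac34v(1-v)=\tfrac14v(1-\sqrt v)(1-3\sqrt v).
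\end{equation}
So $\int m_{3/2}>1/8$, and by continuity we can fix $p\in(3/2,2)$ with
$\int m_p>1/8$. (We check below that $p=601/400$ will do.) For this $p$,
inequality \eqref{eq:key} bounds $M$ by an absolute constant $C$, and
\eqref{eq:size} becomes $|T|\le C(rst)^{1/p}$.

It remains to remove the constant. Regard the Cartesian power $T^k$ as a subset
of $[r]^k\times[s]^k\times[t]^k$, and order each of the three factors
lexicographically. Two distinct elements of $T^k$ are 2-comparable, as one sees
by looking at the first of the $k$ places in which they differ. Therefore
$|T|^k\le C(rst)^{k/p}$. Taking $k$th roots and letting $k\to\infty$ proves the
theorem with $\theta=1/p<2/3$.\qed

\subsection{Remarks}

\subsubsection{The value of $\theta$}

Let $p=\frac32+\delta$ with $\delta=1/400$. The right-hand side of
\eqref{eq:gain} has integral $\frac1{648}-\frac2{1215}+\frac1{2916}=\frac7{29160}$
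over $[0,1/9]$, and there is an equal gain on $[8/9,1]$. Thus
$\int m_{3/2}=\frac18+\frac7{14580}$. Next,
$p(2-p)=\frac34-\delta-\delta^2$, and for $0<v\le1/9$ we have
\[
v^{3/2-\delta}-v^{3/2}\le\delta v^{3/2-\delta}\log(1/v)
\le\frac{\delta v}{e(\frac12-\delta)}\le\tfrac89\delta v\le\delta v(1-v).
\]
Hence $m_p(v)\ge m_{3/2}(v)-(\delta+\delta^2)v(1-v)$ on all of $[0,1]$, and
\[
\int_0^1m_p(v)\,dv-\frac18\ge\frac7{14580}-\frac{\delta+\delta^2}6
>0.00048-0.00042>0.
\]
This confirms that $\theta=400/601$ is admissible.

\subsubsection{Longer tuples}

Let $2\le k<d$, and call a subset of $[n]^d$ $k$-comparable if, of any two of
its elements, one is smaller than the other in at least $k$ coordinates. The
pigeonhole bound for the size of such a set is $n^{d-k+1}$. If we fix the last
$d-k-1$ coordinates, then the first three coordinates of the remaining elements
form distinct triples of a 2-comparable set. So Theorem~\ref{thm:main} improves
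the bound to $n^{d-k+0.997}$. The closing question of \cite{GL} asked for a
power saving for some pair $(d,k)$, and was answered in \cite{FSW}. We now have
one for every pair with $2\le k<d$.

\section{Conclusions and future directions}

The exponent we obtain is still close to 2, and the proof shows why.
Lemma~\ref{lem:near} and the first bound in Lemma~\ref{lem:event} balance
exactly at $p=3/2$, which corresponds to the trivial bound $n^2$. The whole
saving comes from events of probability less than $1/9$ and their complements.
Any reduction of the constant $1/4$ in Lemma~\ref{lem:near} would improve the
exponent directly, through \eqref{eq:key}.

No argument that applies to all 2-comparable sets can reach the exponent $3/2$,
because of the construction of Gowers and Long. Progress towards that exponent
must eventually use the order of the terms, which we have ignored. This suggests
the following question.

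\begin{question}
Can the constant $1/4$ in Lemma~\ref{lem:near} be reduced substantially when $T$
is the set of terms of a 2-increasing sequence?
\end{question}

\end{document}
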